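\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}
\title[The error term for lattice orbits on the boundary]{The optimal error exponent for lattice orbits on the boundary of $\SL(n,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be any lattice in $\SL(n,\R)$, $n\ge 3$. We count the elements of $\Gamma$ of norm less than $T$ that move a given flag into a given domain with Lipschitz boundary. The main term, of order $T^{n(n-1)}$, is due to Gorodnik. We show that the error is $O(T^{n(n-1)-1+\eps})$, uniformly in the flag, and that this exponent is optimal for every $n\ge3$. The proof rests on a mean square estimate for expanding horospheres twisted by a matrix frequency, in which the saving grows with the rank of the frequency.
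\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper, $G=\SL(n,\R)$ with $n\ge3$, and $\Gamma$ is an arbitrary lattice in $G$. We are concerned with the orbits of $\Gamma$ in a compact space $X=G/S$, where the closed subgroup $S$ contains the identity component of a cocompact real algebraic subgroup of $G$. The main case is the Furstenberg boundary, that is, the variety of complete flags in $\R^n$.

Write $\|g\|=(\Tr\, g^\top g)^{1/2}$. For $\Omega\subseteq X$ and $x_0\in X$, put
$$
N_T(\Omega,x_0)=|\{\gamma\in\Gamma:\|\gamma\|<T,\ \gamma x_0\in\Omega\}|.
$$
The group $K=\mathrm{SO}(n)$ is transitive on $X$. Let $m$ be its invariant probability measure. Gorodnik \cite[Theorem 1]{go} deduced from Ratner's theorem that
\begin{equation}\label{eq_go}
N_T(\Omega,x_0)\sim\frac{\gamma_n}{\bar\mu(\Gamma\backslash G)}\,m(\Omega)\,T^{n(n-1)}\qquad\hbox{if }m(\partial\Omega)=0,
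\end{equation}
with $\gamma_n$ and $\bar\mu$ as in Section \ref{sec_ba}, and he raised the problem of estimating the error term. We solve this problem with the best possible exponent.

Fix a $K$-invariant Riemannian metric on $X$. Let $\partial_r\Omega$ be the set of points at distance at most $r$ from both $\Omega$ and its complement, and put
$$
\cP_T(\Omega)=\sup_{r\ge 1/T}\frac{m(\partial_r\Omega)}{r}.
$$
This quantity is bounded if $\Omega$ has Lipschitz boundary. It is $o(T)$ if $m(\partial\Omega)=0$, so the next theorem contains (\ref{eq_go}) for $n\ge3$.

\begin{thm}\label{th_main}
Let $\eps>0$. For every Borel set $\Omega\subseteq X$, every $x_0\in X$ and every $T\ge1$,
$$
\left|N_T(\Omega,x_0)-\frac{\gamma_n}{\bar\mu(\Gamma\backslash G)}m(\Omega)T^{n(n-1)}\right|\ll\big(T^\eps+\cP_T(\Omega)\big)\,T^{n(n-1)-1}.
$$
The implied constant depends only on $\Gamma$, $X$ and $\eps$.
\end{thm}

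Proposition \ref{p_sharp} shows that, for each $n\ge3$, the exponent $n(n-1)-1$ cannot be lowered.

The asymptotic formula (\ref{eq_go}) has analogues for Riemannian balls in other semisimple groups \cite{gm,goh}. Quantitative results have been much weaker than Theorem \ref{th_main}. For the action on projective space, Gorodnik and Nevo \cite{gn2} obtained an unspecified power saving for almost every $x_0$ and continuous subanalytic test functions. Their general counting theorem \cite{gn1} covers sectors and other well-rounded sets, and it has been applied to flags of sublattices of $\Z^n$ in \cite{hk}. For sets of norm $T$ it saves a power of $T$ of order $1/n$. The savings for the full ball $\Omega=X$ in \cite{drs,gny} are of the same order. Blomer and Lutsko \cite{bl} treated the full ball for $\SL(n,\Z)$ and its congruence subgroups, with saving $1$ for $n=3$, $6/5$ for $n=4$, and $1+1/\sqrt2+O(1/n)$ in general; see \cite{cdk} for almost all centers. These two papers use spherical functions and the classification of the residual spectrum, and they do not deal with proper subsets of $X$.

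We derive Theorem \ref{th_main} from a mean square estimate on $\Gamma\backslash G$. Put $d=n-1$ and $e(t)=e^{2\pi it}$. For $p\in\GL(d,\R)$, a column $x\in\R^d$ and a row $z\in\R^d$, let
$$
\hat p=\begin{pmatrix}p&0\\0&1/\det p\end{pmatrix},\quad
u^+(x)=\begin{pmatrix}I&x\\0&1\end{pmatrix},\quad
u^-(z)=\begin{pmatrix}I&0\\z&1\end{pmatrix}.
$$
Singular values are denoted by $s_1\ge s_2\ge\cdots$, and $\hgt(y)=\prod_{i<j}s_i(y)/s_j(y)$ for $y\in G$. For a function $\Psi$ on $G$ with compact support, put
$$
\Theta_y\Psi(\Gamma g)=\sum_{\gamma\in\Gamma}\Psi(g^{-1}\gamma y).
$$
Let $\Var_y(\Psi)$ be the squared $L^2$-norm of the part of $\Theta_y\Psi$ orthogonal to the constants.

Let $c_0=c_0(n)>0$ be small. Fix smooth functions $\varphi(z)$, $\omega(p)$, $\phi(x)$ with compact support, the last two supported in $\|p-I\|\le c_0$ and $|x|\le c_0$. Fix also a smooth map $x\mapsto p_x\in\GL(d,\R)$ on $|x|\le1/4$, with $\|p_x-I\|\le c_0$ on $\supp\phi$. For a function $\alpha$ on $d\times d$ matrices, put
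$$
\psi_\alpha(p)=\omega(p)\int\alpha(\xi)\,e(\Tr\,\xi p)\,d\xi .
$$
Let $\sigma_{\alpha,\Lambda}$ be the density, with respect to Haar measure, of the image of $\varphi(z)\psi_\alpha(p)\phi(x)\,dz\,dp\,dx$ under the map
$$
(z,p,x)\mapsto u^-(\Lambda z)\,\hat p\,\hat p_x\,u^+(x).
$$

\begin{thm}\label{th_var}
Let $\eps,A>0$, $T\ge2$ and $\Lambda,Q,\|y\|\in[1,T^A]$. Suppose that $|\alpha|\ll1$ and that $s_1(\xi)\le Q$ whenever $\alpha(\xi)\neq0$.
\begin{enumerate}
\item[(a)] We have $\Var_y(\sigma_{\alpha,\Lambda})\ll\hgt(y)\,Q^{2d^2+2}\Lambda^{-1+\eps}$.
\item[(b)] Let $1\le j\le d$ and $T^\eps\le s\le Q$. If $s_j(\xi)\ge s$ whenever $\alpha(\xi)\ne0$, then
$$
\Var_y(\sigma_{\alpha,\Lambda})\ll\hgt(y)\left(\frac{T^\eps Q}{s\Lambda}\right)^{j}\|\alpha\|_2^2+T^{-A}.
$$
\end{enumerate}
The constants depend on $\Gamma,\eps,A,\varphi,\omega$ and on bounds for finitely many derivatives of $\phi$ and $p_x$.
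\end{thm}

\noindent{\bf Remarks.}
\begin{enumerate}
\item[1.] The spectral gap gives only the saving $\Lambda^{-1}$ of part (a). Part (b) raises it to the power $j$ for frequencies of rank $j$, and the frequencies of small rank occupy a small volume (Lemma \ref{l_rank}). We use neither the arithmeticity of $\Gamma$ nor any description of its spectrum.

\item[2.] The link between rank and decay goes back to Howe \cite{ho}, and the localization in frequency is in the spirit of Nelson and Venkatesh \cite{nv}. Part (b) is proved by unfolding the square of a Poincar\'e series, as in the spectral large sieve \cite{di}. The integral in Lemma \ref{l_rank} is of Gindikin--Karpelevich type.

\item[3.] We do not know whether $T^\eps$ can be removed. The exponent is optimal for the theorem as a whole, and in particular for the Furstenberg boundary. For special $\Gamma$, $X$ or $\Omega$ the error may be smaller, as \cite{bl} shows for $\Omega=X$.

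\item[4.] For $n=2$, the same statement would include the conjectured bound in the hyperbolic circle problem for $\SL(2,\Z)$. Error terms for $n=2$ follow from the work of Good \cite{gd}.
\end{enumerate}

Section \ref{sec_ex} contains examples and the proof of optimality. Coordinates and volume estimates are set up in Section \ref{sec_ba}. In Section \ref{sec_th1} we prove Theorem \ref{th_main}, assuming Theorem \ref{th_var}. Section \ref{sec_mc} collects two facts about $L^2(\Gamma\backslash G)$, which are used in Section \ref{sec_th2} to prove Theorem \ref{th_var}.

\section{Examples}\label{sec_ex}

\begin{enumerate}
\item[1.] Let $X$ be a projective space, a Grassmannian or a flag variety. If $\Omega$ is semialgebraic or has Lipschitz boundary, the error in (\ref{eq_go}) is $O(T^{n(n-1)-1+\eps})$. If $m(\partial_r\Omega)\ll r^\eta$ with $0<\eta<1$, it is $O(T^{n(n-1)-\eta})$.

\item[2.] Let $\Gamma=\SL(n,\Z)$, $X=\mathbb{P}^{n-1}$ and $x_0=[e_1]$. The sets
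$$
\Omega_1=\{[v]:v_1v_2>0\},\qquad\Omega_2=\{[v]:v_1v_2\ge0\}
$$
have the same measure, and $\cP_T(\Omega_i)\ll1$.
\end{enumerate}

\begin{pro}\label{p_sharp}
In Example 2, for every large $T$ the error in (\ref{eq_go}) has absolute value $\gg T^{n(n-1)-1}$ for at least one of $\Omega_1$, $\Omega_2$. The same holds for their preimages in the Furstenberg boundary, with $x_0$ the standard flag.
\end{pro}

\begin{proof}
It suffices to produce $\gg T^{n(n-1)-1}$ elements $\gamma\in\Gamma$ with $\gamma_{11}=0$ and $\|\gamma\|\ll T$. We choose columns of length $O(T)$ one at a time, so that the first $i$ of them generate a primitive sublattice $\mathcal L_i$. There are $\gg T^{n-1}$ choices for the first column.

Let $1\le i\le n-2$. The projection of $\Z^n$ to $\mathcal L_i^\perp$ has rank $n-i\ge2$ and covolume $1/\det\mathcal L_i$, and it is generated by vectors of length at most $1$. So it has a reduced basis $b_1,b_2,\ldots$ with $|b_l|\ll1$ and $\prod|b_l|\asymp1/\det\mathcal L_i$. The combinations $\sum x_lb_l$ with $1\le x_l\le T/|b_l|$ and $\gcd(x_1,x_2)=1$ give $\gg T^{n-i}\det\mathcal L_i$ primitive vectors of length $O(T)$. Each has $\gg T^i/\det\mathcal L_i$ lifts of length $O(T)$, because $\mathcal L_i$ has a fundamental domain of diameter $O(T)$. Hence there are $\gg T^n$ choices for column $i+1$.

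Finally, a last column giving determinant $1$ can be reduced modulo $\mathcal L_{n-1}$ to length $O(T)$. The total is $\gg T^{n-1+n(n-2)}$, as required.
\end{proof}

\section{Basic facts}\label{sec_ba}

We assume from now on that $T$ is large. Let $\cT$ be the group of upper triangular $d\times d$ matrices with positive diagonal, and let $a_L=\widehat{L^{1/n}I}$. Then
$$
\hat pu^+(x)\hat p^{-1}=u^+((\det p)px),\quad a_Lu^+(x)=u^+(Lx)a_L,\quad u^-(z)a_L=a_Lu^-(Lz).
$$
The Iwasawa decomposition reads $g=k\hat\beta u^+(t)$ with $k\in K$, $\beta\in\cT$, $t\in\R^d$. In these coordinates, the Haar measure used in \cite{go} is
$$
d\mu=dk\,d\lambda(\beta)\,dt,\qquad d\lambda(\beta)=\prod_i\beta_{ii}^{n-i}\prod_{i\le j}d\beta_{ij},
$$
where $dk$ has mass one. We write $\bar\mu$ for the induced measure on $\Gamma\backslash G$. Note that $d\lambda(\beta p)=(\det p)^nd\lambda(\beta)$ for $p\in\cT$.

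Let $q(t)\in\cT$ be the unique matrix such that $q(t)(I,t)$ has orthonormal rows. Put
$$
\kappa(t)=\det q(t)=(1+|t|^2)^{-1/2},\qquad b(t)=\widehat{q(t)}\,u^+(t).
$$
Each $g\in G$ can be written uniquely as
\begin{equation}\label{eq_coord}
g=k\,\widehat{T\beta}\,b(t),
\end{equation}
and then
\begin{equation}\label{eq_haar}
d\mu=T^{nd}\kappa(t)^n\,dk\,d\lambda(\beta)\,dt,\qquad
\|g\|^2=T^2\|\beta\|^2+\big(T^d\kappa(t)\det\beta\big)^{-2}.
\end{equation}
The first $d$ rows of $k^{-1}g$ have norm $T\|\beta\|$. Integrating a Gaussian in these rows gives
\begin{equation}\label{eq_gamma}
\mu\{\|\beta\|<1\}=\gamma_nT^{nd},\qquad
\gamma_n=\frac{\pi^{nd/4}}{2^d\,\Gamma(1+nd/2)}\prod_{i=1}^d\Gamma\Big(\frac i2\Big).
\end{equation}

\begin{lem}\label{l_move}
Let $|x|\le1/4$, $t'=t+q(t)^{-1}x$ and $p=q(t')q(t)^{-1}$. Then $p=I+O(|x|)$, the derivatives of $p$ in $x$ are bounded uniformly in $t$, and
$$
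b(t')=\hat p\,u^+(\kappa(t)x)\,b(t).
$$
Moreover, $a_{1/\kappa(t)}b(t)\in u^-(c^\top)\,a_{1/\kappa(t)}K$ for some $c$ with $|c|\le1$.
\end{lem}

\begin{proof}
The last column $c=q(t)t$ of $q(t)(I,t)$ satisfies $|c|\le1$. The matrix $p\in\cT$ is determined by $p(I+xc^\top+cx^\top+xx^\top)p^\top=I$, which gives the bounds. The formula for $b(t')$ follows from the commutation relations.

The rows of $\kappa(t)^{1/n}a_{1/\kappa(t)}b(t)$ are those of $q(t)(I,t)$, followed by $e_n^\top$. Complete the former to an orthonormal basis. In this basis $e_n^\top$ has coordinates $(c^\top,\kappa(t))$, and the last assertion follows.
\end{proof}

By Lemma \ref{l_move}, the norms $|q(t)\,\cdot\,|$ form a slowly varying family. Fix a small $c_1>0$, depending on $c_0$. By \cite[Theorem 1.4.10]{hor} there is a smooth partition of unity $1=\sum_\iota w_\iota(t)$ with the following properties. Each $w_\iota\ge0$ is supported in a ball $\{t_\iota+q(t_\iota)^{-1}x:|x|\le c_1\}$, these balls have bounded overlap, and the derivatives of $w_\iota$ in $x$ are uniformly bounded. The ball with center $t_\iota$ has measure $\asymp\kappa(t_\iota)^d$ with respect to $\kappa(t)^ndt$. Hence
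\begin{equation}\label{eq_sum}
\sum_\iota\kappa(t_\iota)^d\ll1,\qquad\sum_{\kappa(t_\iota)\ge1/T}\kappa(t_\iota)^{d-1}\ll\log T.
\end{equation}

For $\delta\in\{1,\frac12,\frac14,\ldots\}^d$, put $w_\delta(\beta)=\prod_iw_0(\beta_{ii}/\delta_i)$. Here $w_0\ge0$ is smooth, supported in $[1,4]$, and chosen so that $\sum_\delta w_\delta=1$ on $\|\beta\|\le2$. We call a pair $(\delta,\iota)$ a {\it cell}, and attach to it the numbers
$$
\Delta=\delta_1\cdots\delta_d,\quad D=\delta_1\cdots\delta_{d-1},\quad\kappa=\kappa(t_\iota),\quad\theta=\Delta^2D\kappa.
$$
The cell is {\it good} if $\theta\ge1/T$, and {\it bad} otherwise. We have
\begin{equation}\label{eq_mass}
\lambda\{\|\beta\|\ll1,\ \beta_{ii}\ll\delta_i\hbox{ for all }i\}\ll\prod_i\delta_i^{n-i+1}\le\Delta^2D.
\end{equation}
Let $w$ be a smooth function with $0\le w\le1$, equal to $1$ on $[\frac15,1]$ and supported in $[\frac18,2]$. Since $\lambda$ is homogeneous, (\ref{eq_mass}) implies that
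\begin{equation}\label{eq_dens}
\int|\chi(\|\beta\|^2)|\,w(\|\beta\|^2)w_\delta(\beta)\,d\lambda(\beta)\ll\Delta^2D\,\|\chi\|_{L^1(\R)}.
\end{equation}

\begin{lem}\label{l_count}
Let $W$ be a fixed compact neighborhood of the identity. Then $|\Gamma g\cap E|\ll\mu(WE)$ for all $g\in G$ and all $\sigma$-compact $E\subseteq G$. Moreover, the following bounds hold both for $|\Gamma g\cap E|$ and for $\mu(E)$.
\begin{enumerate}
\item[(i)] $O(T^{nd}\theta\kappa^{d-1})$, if $(\delta,\iota)$ is good and $E$ is given in the coordinates (\ref{eq_coord}) by $\|\beta\|\ll1$, $\beta_{ii}\asymp\delta_i$, $|q(t_\iota)(t-t_\iota)|\le2c_1$.
\item[(ii)] $O(Z^{nd}\Delta^2D)$, if $Z^{-n}=\Delta^2D$ and $E$ consists of the points $k\widehat{Z\beta}u^+(x)$ with $\|\beta\|\ll1$, $\beta_{ii}\asymp\delta_i$, $|x|\le1$.
\item[(iii)] $O(T^{nd-1+\eps})$, if $E$ consists of the points with $\|\beta\|\le1$ that lie in the support of $w_\delta w_\iota$ for some bad cell.
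\end{enumerate}
\end{lem}

\begin{proof}
If $W_0\subseteq W$ is small, the sets $W_0\gamma g$ are disjoint. This gives the first assertion.

We may assume that $W$ is symmetric. For $h\in W$, write $hk=k'\hat\beta_1u^+(x_1)$ with $\beta_1^{\pm1}$ and $x_1$ bounded. For $\|\beta\|\ll1$ we have $\|\beta^{-1}\|\ll1/\det\beta$, so
\begin{equation}\label{eq_left}
hk\,\widehat{T\beta}=k'\,\widehat{T\beta_1\beta}\,u^+(x_2),\qquad|x_2|\ll T^{-n}(\det\beta)^{-2}.
\end{equation}
In case (ii), apply this with $Z$ in place of $T$. Then $x_2=O(1)$, so $WE$ lies in a set of the same shape, and (\ref{eq_mass}) gives the bound. In case (i), $|x_2|/\kappa\ll T^{1-n}$, and the same conclusion follows from Lemma \ref{l_move}.

For (iii), put $\theta(g)=\kappa(t)(\det\beta)^2\prod_{i<d}\beta_{ii}$. By (\ref{eq_left}) and Lemma \ref{l_move}, if $\|\beta\|\ll1$ and $\theta(g)\ge1/T$, then $\theta(hg)\asymp\theta(g)$. Since $\theta(g)\ll1/T$ and $\|g\|$ may be large on $E$, we check the norm separately: the first $d$ singular values of $g$ are $O(T)$ unless the last term in (\ref{eq_haar}) dominates. So for the count we only assert, and only use, the bound for $E\cap\{\|g\|\le T\}$. On $W(E\cap\{\|g\|\le T\})$ we have $\|g\|\ll T$, hence $\|\beta\|\ll1$, and the observation above gives $\theta(g)\ll1/T$. A dyadic box in the variables $\beta_{11},\ldots,\beta_{dd},\kappa(t)$, with $\|\beta\|\ll1$, has measure $O(T^{nd}\theta(g))$. Summing over the boxes with $\theta(g)\ll1/T$ gives $O(T^{nd-1}(\log T)^d)$. This also bounds $\mu(E)$.
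\end{proof}

In case (iii), the count is always to be understood with the restriction $\|g\|\le T$ made in the proof.

\begin{lem}\label{l_rank}
Let $1\le j<d$ and $R_1,S_1,\ldots,S_j\ge1$. Consider the $d\times d$ matrices $\xi$ whose entries on and below the diagonal have absolute value at most $R_1$, and which satisfy $s_i(\xi)\le S_i$ for $i\le j$ and $s_{j+1}(\xi)\le1$. They form a set of volume
$$
\ll R_1^{j(2d-j)}\prod_{i\le j}(1+S_i/R_1)^{d-1+\eps}.
$$
\end{lem}

\begin{proof}
Let $J_d(\eta)=\int\det(I+\zeta^\top\zeta)^{-\eta/2}d\zeta$, where $\zeta$ runs over strictly upper triangular $d\times d$ matrices. Write $\zeta=\left(\begin{smallmatrix}0&z\\0&\zeta'\end{smallmatrix}\right)$ and $B=I+\zeta'^\top\zeta'$. Then $\det(I+\zeta^\top\zeta)=(1+zB^{-1}z^\top)\det B$. Integration in $z$ gives $J_d(\eta)\ll_\eta J_{d-1}(\eta-1)$ for $\eta>d-1$. By induction, $J_d(\eta)<\infty$ for $\eta>d-1$.

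Tile the space of matrices by cubes of side $R_1$. A cube that meets our set has center $R_1(\zeta+O(1))$, where $\zeta$ is integral and strictly upper triangular. On the unit cube around $\zeta$,
$$
\det(I+\zeta^\top\zeta)^{1/2}\ll\Pi:=\prod_{i\le j}(1+S_i/R_1).
$$
Since $J_d(d-1+\eps)$ is finite, there are $O(\Pi^{d-1+\eps})$ such cubes.

If $s_{j+1}(\xi)\le1$, then $\xi$ is within $O(1)$ of a matrix of rank at most $j$. That matrix has $j$ rows of which all others are combinations with coefficients in $[-1,1]$; take independent rows spanning maximal volume. So every row of $\xi$ is within $O(1)$ of the span of some $j$ rows of $\xi$. In one cube, these $j$ rows range over volume $R_1^{jd}$, and each remaining row over volume $O(R_1^j)$. The product is $O(R_1^{j(2d-j)})$.
\end{proof}

\section{Proof of Theorem \ref{th_main}}\label{sec_th1}

By \cite[\S4]{go}, $S$ contains a conjugate of the identity component of the upper triangular subgroup. So this identity component fixes a point $o\in X$. Write $x_0=k_0o$ with $k_0\in K$, and let $\tilde\Omega=\{k\in K:ko\in\Omega\}$. Then $N_T(\Omega,x_0)$ is the number of $g\in\Gamma k_0$ with $\|g\|<T$ whose coordinate $k$ lies in $\tilde\Omega$. For a function $F$ on $G$, put
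$$
\cE(F)=\sum_{g\in\Gamma k_0}F(g)-\frac1{\bar\mu(\Gamma\backslash G)}\int F\,d\mu .
$$
Let $\cP=1+\cP_T(\Omega)$, and let $\eps$ be small. We write $U\lesssim V$ for $U\ll T^{C\eps}V$ with $C$ depending only on $n$.

\begin{pro}\label{p_cell}
Let $(\delta,\iota)$ be a good cell, and let $R_1,R_2\ge1$ satisfy $R_1R_2\le T^{1+\eps}\theta$. Let $f\in C^\infty(K)$ have $\|f\|_{C^\ell}\ll_\ell R_2^\ell$ for all $\ell\ge0$, and $\|f\|_2^2\ll\cP/R_2$. Let $\chi$ be a function on $\R$ whose Fourier transform is $O(1/R_1)$ and is supported in $R_1/2\le|\cdot|\le R_1$, or in $[-1,1]$ if $R_1=1$. In the coordinates (\ref{eq_coord}), put
$$
F_0(k,\beta)=f(k)\chi(\|\beta\|^2)w(\|\beta\|^2)w_\delta(\beta),\qquad F=F_0(k,\beta)w_\iota(t).
$$
Then $|\cE(F)|\lesssim T^{nd-1}\kappa^{d-1}\cP^{1/2}$.
\end{pro}

\begin{proof}[Proof of Theorem \ref{th_main}]
By summation over dyadic shells, it suffices to count the points with $T/2\le\|g\|<T$. Let $J=[\frac14,1]$. By (\ref{eq_gamma}), the expected main term is $m(\Omega)\mu\{\|\beta\|^2\in J\}/\bar\mu(\Gamma\backslash G)$. Insert the partition of unity $\sum w_\delta w_\iota$ in the count and in this main term. The bad cells contribute $O(T^{nd-1+\eps})$ to both, by Lemma \ref{l_count}(iii).

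Fix a good cell. On it, $0\le\|g\|^2/T^2-\|\beta\|^2\le1/T$ by (\ref{eq_haar}). So the indicator of the shell lies between the indicators of $\|\beta\|^2\in J^-$ and of $\|\beta\|^2\in J^+$, where $J^-=[\frac14,1-\frac1T]$ and $J^+=[\frac14-\frac1T,1]$. For $i\ge0$, take the Beurling--Selberg functions \cite{va}
$$
\chi_i^-\le1_{J^-},\qquad\chi_i^+\ge1_{J^+},\qquad\|\chi_i^\pm-1_{J^\pm}\|_1=2^{-i},
$$
whose Fourier transforms are supported in $[-2^i,2^i]$. These transforms are $O((1+|\cdot|)^{-1})$.

For $i\ge1$, choose $f_i^+:K\to[0,1]$ equal to $1$ on the $2^{-i}$-neighborhood of $\tilde\Omega$, vanishing outside its $2^{1-i}$-neighborhood, and with $\|f_i^+\|_{C^\ell}\ll_\ell2^{i\ell}$. Define $1-f_i^-$ in the same way for the complement of $\tilde\Omega$. Put $f_0^+=1$ and $f_0^-=0$. The sequence $f_i^+$ decreases, the sequence $f_i^-$ increases, and $f_i^-\le1_{\tilde\Omega}\le f_i^+$. For $2^i\le T$ we have $\|f_i^+-f_i^-\|_1\ll\cP2^{-i}$.

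Let $M$ and $M'$ be the largest integers with $2^M\le T^{1+\eps}\theta$ and $2^{M'}\le\min(2^M,T)$. Define functions on $K\times\R$ by
$$
H^\pm=f_0^\pm\chi_M^++\sum_{i=1}^{M'}(f_i^\pm-f_{i-1}^\pm)\chi^-_{M-i}.
$$
By monotonicity, the indicator of the set being counted lies, on our cell, between $H^-(k,\|\beta\|^2)w(\|\beta\|^2)$ and $H^+(k,\|\beta\|^2)w(\|\beta\|^2)$. Also
$$
\|H^\pm-1_{\tilde\Omega}1_J\|_1\ll\cP\big((M+1)2^{-M}+T^{-1}\big).
$$
By (\ref{eq_haar}) and (\ref{eq_dens}), replacing the indicator by $H^\pm$ changes the main term of the cell by
$$
O\big(T^{nd-1}\kappa^{d-1}\cP\,(T^{-\eps}\log T+\theta)\big).
$$
Splitting the Fourier transforms of the $\chi_i^\pm$ dyadically, we write $H^\pm$ as a sum of $O((\log T)^2)$ products $f\chi$ as in Proposition \ref{p_cell}. So the remaining error for the cell is $\lesssim T^{nd-1}\kappa^{d-1}\cP^{1/2}$.

Only $O((\log T)^d)$ values of $\delta$ occur in good cells. By (\ref{eq_sum}), the total error is
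$$
\ll T^{nd-1}\big(\cP+T^{C\eps}\cP^{1/2}\big)\ll T^{nd-1}\big(\cP+T^{2C\eps}\big).
$$
Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p_cell}]
We call a function {\it negligible} if it is supported in a ball of radius $T^{O(1)}$ and is $O(T^{-A})$, where $A$ can be made as large as we wish. Such functions contribute $O(1)$ to $\cE$. In a convolution, a group element stands for its Dirac mass, and a measure on $\GL(d,\R)$ stands for its image under $p\mapsto\hat p$.

\medskip\noindent{\it Step 1: Factorization.}
Put
$$
Z=(\Delta^2D)^{-1/n},\qquad L=T^n\theta\ge T^d,\qquad g_0=a_{1/\kappa}b(t_\iota).
$$
Write $t=t_\iota+q(t_\iota)^{-1}x$, and let $p_x=q(t)q(t_\iota)^{-1}$ and $\phi(x)=w_\iota(t)(\det p_x)^n$. By Lemma \ref{l_move}, these are admissible in Theorem \ref{th_var} with uniform bounds, and
$$
w_\iota(t)\kappa(t)^ndt=\kappa^d\phi(x)\,dx,\qquad a_{L/\kappa}b(t)=a_L\hat p_xu^+(x)g_0.
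$$
Let $\nu$ be the image of $\phi(x)\,dx$ under $x\mapsto a_{L/\kappa}b(t)$. Fix a smooth $\phi_0$ of integral one, supported in $|x'|\le1$, and define
$$
F_1\big(k\,\widehat{Z\beta}\,u^+(x')\big)=F_0(k,\beta)\phi_0(x').
$$
We claim that
\begin{equation}\label{eq_fact}
F=L^d\,F_1*\nu+O(R_1/L),
\end{equation}
with the error supported in a set as in Lemma \ref{l_count}(i).

Indeed, $F\,d\mu$ is the image of $T^{nd}\kappa^dF_0(k,\beta)\phi(x)\,dk\,d\lambda(\beta)\,dx$ under the map (\ref{eq_coord}). Since $L^dZ^{nd}=T^{nd}\kappa^d$, the measure $L^d(F_1*\nu)\,d\mu$ is the average, against $\phi_0(x')\,dx'$, of the images of the same measure under
$$
(k,\beta,x)\mapsto k\,\widehat{Z\beta}\,u^+(x')\,a_{L/\kappa}b(t)=k\,\widehat{T\beta}\,u^+(\kappa x'/L)\,b(t).
$$
By Lemma \ref{l_move}, the last point has coordinates $(k,\beta p_xp_{x^*}^{-1},x^*)$, where $x^*=x+p_x^{-1}x'/(L\det p_x)$. This change of variables has Jacobian $1+O(1/L)$. It changes $\phi$ by $O(1/L)$. It changes $F_0$ by $O(R_1/L)$, since $p_xp_{x^*}^{-1}\in\cT$ is within $O(1/L)$ of $I$. This proves (\ref{eq_fact}).

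As $R_1/L\le T^{\eps-d}$, Lemma \ref{l_count}(i) shows that the error in (\ref{eq_fact}) is acceptable.

\medskip\noindent{\it Step 2: Derivatives of $F_1$.}
Put $R_3=R_2/D$ and $R=\max(R_1,R_3)$. Write $F_1=\chi(\|\beta\|^2)F_1^\circ$. We show that the derivatives of order $\ell$ with respect to right translation satisfy
\begin{equation}\label{eq_der}
\begin{array}{ll}
O(R_3^\ell)\hbox{ for }F_1^\circ\hbox{ along }G,&O(R^\ell)\hbox{ for }F_1\hbox{ along }G,\\[2pt]
O(R_1^\ell)\hbox{ for }F_1\hbox{ along }\cT,&O(R_3^\ell)\hbox{ for }F_1\hbox{ along }\mathrm{SO}(d).
\end{array}
\end{equation}
Let $g=k\widehat{Z\beta}u^+(x')$ be in the support, and put
$$
g_*=g/Z=k\begin{pmatrix}\beta&\beta x'\\0&\eta\end{pmatrix},\qquad\eta=Z^{-n}/\det\beta\asymp\Delta D.
$$
Then $\|g_*\|\ll1$, and $\|g_*^{-1}\|\ll1/\eta$ because $\|\beta^{-1}\|\ll1/\Delta$.

For $h$ near $1$, let $v_i(h)=g_*he_1\wedge\cdots\wedge g_*he_i$. We have $|v_i(1)|\gg D$ for $i<d$, and $\|\wedge^dg_*\|\ll\det\beta=|v_d(1)|$. So all derivatives of $v_i(h)/|v_i(1)|$ are $O(1/D)$. The coordinate $k$ of $gh$ is a smooth function of the unit vectors $v_i/|v_i|$, and $\beta_{ii}=|v_i|/|v_{i-1}|$ with $|v_0|=1$. Hence the derivatives of order $\ell$ of $k$ and of $\beta_{ii}/\delta_i$ are $O(D^{-\ell})$.

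The vector $\eta^2(h^\top g_*^\top g_*h)^{-1}e_n$ has bounded derivatives. It is proportional to $(-x'(gh),1)$, with equality at $h=1$. So $x'$ has bounded derivatives. The same is true of $\|\beta\|^2$, which is the squared norm of the first $d$ columns of $g_*h$. This gives the first line of (\ref{eq_der}).

Right translation by $p\in\cT$ fixes $k$ and replaces $\beta$ by $\beta p$, while right translation by $\mathrm{SO}(d)$ fixes $\|\beta\|$. This gives the second line.

\medskip\noindent{\it Step 3: Reproducing measures.}
Choose $\varphi_0\in C_c^\infty(\R)$ of integral one whose moments of orders $1,\ldots,\ell-1$ vanish, with $\ell$ large in terms of $\eps$. Given a chart $x\mapsto h(x)$ of a subgroup and a scale $R'$, consider the image of $\prod_i\varphi_0(x_i)\,dx$ under $x\mapsto h(T^{-\eps}x/R')$. We use four such measures:
$$
\begin{array}{lll}
\rho_-:&h=u^-(x),&R'=R;\\
\rho_1:&h=I+x,\ x\hbox{ any }d\times d\hbox{ matrix},&R'=R;\\
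\rho_2:&h=I+x,\ x\hbox{ upper triangular},&R'=R_1;\\
\rho_3:&h=\exp x,\ x\hbox{ skew-symmetric},&R'=R_3.
\end{array}
$$
They have bounded total variation. By (\ref{eq_der}) and Taylor's formula, $F_1*\rho-F_1$ is negligible for each of them. We distinguish two cases, and define a measure $\psi$ accordingly:
$$
\begin{array}{lll}
\hbox{Case I:}&R_1\Delta^2\le T^{2\eps}R_3,&\psi=\rho_1*\rho_2;\\
\hbox{Case II:}&R_1\Delta^2>T^{2\eps}R_3,&\psi=\rho_1*\rho_3.
\end{array}
$$
In both cases $F_1-F_1*\rho_-*\psi$ is negligible.

The measure $\psi$ has a smooth density on the space of $d\times d$ matrices, supported near $I$. Let $\hat\psi(\xi)=\int e(-\Tr\,\xi p)\,d\psi(p)$, and take $\omega=1$ near $I$. Then $\psi=\psi_{\hat\psi}$ and $|\hat\psi|\ll1$. Integrating first against $\rho_1$, we see that $\hat\psi$ decays rapidly for $\|\xi\|>T^\eps R$. So we may restrict it to $\|\xi\|\le T^{2\eps}R$.

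In Case I we also have $\hat\psi(\xi)=\int\hat\rho_2(\xi p)\,d\rho_1(p)$, where $\xi p=\xi+O(T^\eps)$ in this range. So we may further assume that the entries of $\xi$ on and below the diagonal are at most $T^{2\eps}R_1$ in absolute value.

\medskip\noindent{\it Step 4: Cauchy--Schwarz.}
Let $\alpha$ be the restriction of $\hat\psi$ to a bounded set, and let $\Lambda=L/(T^\eps R)$. We have $\Lambda\ge1$, because $R\lesssim T$. With $\varphi(z)=\prod\varphi_0(z_i)$,
$$
\rho_-*\psi_\alpha*\nu=a_L*\sigma_{\alpha,\Lambda}*g_0.
$$
Put $y=k_0g_0^{-1}$ and $\tilde F_1(\Gamma g)=\sum_\gamma F_1(\gamma g)$. By unfolding,
$$
\sum_\gamma(F_1*a_L*\sigma_{\alpha,\Lambda})(\gamma y)=\int_{\Gamma\backslash G}\tilde F_1(\Gamma g)\,\Theta_y\sigma_{\alpha,\Lambda}(\Gamma ga_L)\,d\bar\mu .
$$
The mean value of $\Theta_y\sigma_{\alpha,\Lambda}$ produces exactly the term subtracted in $\cE$. By Lemma \ref{l_count}(ii) and (\ref{eq_dens}),
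$$
\|\tilde F_1\|_2^2\ll Z^{nd}\Delta^2D\,\|F_1\|_2^2\ll(Z^{nd}\Delta^2D)^2\frac{\cP}{R_1R_2}.
$$
Therefore
$$
L^d|\cE(F_1*\rho_-*\psi_\alpha*\nu)|\ll T^{nd}\kappa^{d-1}\theta\Big(\frac{\cP}{R_1R_2}\Var_y(\sigma_{\alpha,\Lambda})\Big)^{1/2}.
$$
It remains to split $\hat\psi$, apart from negligible contributions, into $\lesssim1$ pieces $\alpha$ satisfying
\begin{equation}\label{eq_goal}
\Var_y(\sigma_{\alpha,\Lambda})\lesssim R_1R_2\,(T\theta)^{-2}.
\end{equation}
By Lemma \ref{l_move}, $\hgt(y)\ll\kappa^{-d}$ and $\|y\|\ll T$. Recall also that $R_1R_2\lesssim T\theta$ and $T\theta\ge1$.

\medskip\noindent{\it Step 5: Case I.}
Here $R\lesssim R_2/(\Delta^2D)$, so
\begin{equation}\label{eq_RR}
R_1R\lesssim R_1R_2\,\kappa/\theta\lesssim T.
\end{equation}
Thus $(R_1R)^d\lesssim L$. We also have $R_1R^n\lesssim L$. For $R=R_1$ this holds because $n+1\le2d$. For $R=R_3$ it holds because $R_1R\lesssim T\Delta^2\kappa$ and $\Delta^{2n}\le\Delta^2D$. So, with $U=R_1^dR^{d-1}$,
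\begin{equation}\label{eq_Lam}
U\lesssim\Lambda,\qquad R_1R^d\lesssim\Lambda.
\end{equation}
We will prove that $\Var_y(\sigma_{\alpha,\Lambda})\lesssim\kappa^{-d}U/\Lambda$. This gives (\ref{eq_goal}), since by (\ref{eq_RR})
$$
\kappa^{-d}U/\Lambda\lesssim\kappa^{-d}(R_1R)^d/L\lesssim(R_1R_2)^d(T\theta)^{-n}\lesssim R_1R_2(T\theta)^{-2}.
$$

Split $\hat\psi$ according to the number $j$ of singular values of $\xi$ that are at least $T^\eps$, and according to their dyadic sizes $S_i\le s_i(\xi)<2S_i$, $i\le j$. Here $T^\eps\le S_i\lesssim R$. For $j=0$, Theorem \ref{th_var}(a) gives the claim.

For $j\ge1$, let $\mathcal V$ be the volume of the piece. By Theorem \ref{th_var}(b), it suffices to show that
\begin{equation}\label{eq_N}
(S_1/S_j)^j\,\mathcal V\lesssim U\Lambda^{j-1}.
\end{equation}
For $j<d$, we estimate $\mathcal V$ by Lemma \ref{l_rank}, after scaling $\xi$ by $T^{-2\eps}$.

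If $j=1$, then $\mathcal V\lesssim R_1^{2d-1}(R/R_1)^{d-1}=U$.

If $2\le j<d$, then $(R/S_j)^j(1+S_j/R_1)^{d-1}\lesssim R_1^j(R/R_1)^{d-1}$, as one sees by treating $S_j\le R_1$ and $S_j>R_1$ separately. So the left side of (\ref{eq_N}) is
$$
\lesssim R_1^{j(2d-j)+j}(R/R_1)^{j(d-1)}=R_1^{j(d+2-j)}R^{j(d-1)}\le U^j,
$$
and (\ref{eq_Lam}) applies.

If $j=d$, we use the trivial bounds $\mathcal V\lesssim R_1^{d(d+1)/2}R^{d(d-1)/2}$ and $S_1/S_d\lesssim R$. Since $d\ge2$, the left side of (\ref{eq_N}) is
$$
\lesssim(R_1R)^{d(d+1)/2}\le(R_1R)^{d^2-d+1}=U^{d-1}R_1R^d\lesssim U\Lambda^{d-1}.
$$

\medskip\noindent{\it Step 6: Case II.}
Here $R=R_1$. Put $s=T^{-\eps}R_1\Delta^2$, so that $s\ge T^\eps R_3$.

First let $\alpha$ be the part of $\hat\psi$ on which $s_d(\xi)<s$. We show that $F_1*\psi_\alpha$ is negligible; by Step 3, so is $F_1*\rho_-*\psi_\alpha$. Let $\mathbf X$ be the matrix of the first $d$ columns of $g/Z$. Then $(F_1*\psi_\alpha)(g)$ is a superposition, of total mass $T^{O(1)}$, of integrals
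$$
\int F_1^\circ(g\hat p^{-1})\,\omega(p)\,e\big(\tau\|\mathbf Xp^{-1}\|^2+\Tr\,\xi p\big)\,dp,\qquad|\tau|\asymp R_1.
$$
Choose a unit vector $v$ with $|\xi v|<s$. Replace $p$ by $\exp(r\,vv^\top)p$, and average over $r$ against a fixed bump function near $0$. The phase changes by
$$
(e^{-2r}-1)\,\tau|\mathbf Xp^{-1}v|^2+(e^r-1)\,v^\top p\,\xi v.
$$
On the support, $|\mathbf Xp^{-1}v|\gg\Delta$. So the coefficient of $e^{-2r}-1$ has absolute value $\gg T^\eps s$. By (\ref{eq_der}), the rest of the integrand has derivatives of order $\ell$ in $r$ of size $O(s^\ell)$. Repeated integration by parts in $r$ proves the assertion.

Now let $\alpha$ be the part on which $s_d(\xi)\ge s$. The density of $\rho_1$ is $\lesssim R_1^{d^2}$, and a ball of radius $O(T^{-\eps}/R_1)$ has $|\rho_3|$-measure $\ll(R_3/R_1)^{d(d-1)/2}$. Hence
$$
\|\alpha\|_2^2\le\|\psi\|_\infty\|\psi\|_1\lesssim R_1^{d(d+1)/2}R_3^{d(d-1)/2}.
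$$
Theorem \ref{th_var}(b) with $j=d$ and $Q=T^{2\eps}R_1$ gives
$$
\Var_y(\sigma_{\alpha,\Lambda})\lesssim\frac{(R_1R_2)^{d(d+3)/2}}{\kappa^d\Delta^{2d}D^{d(d-1)/2}L^d}\le\frac{(R_1R_2)^{d(d+3)/2}}{(T\theta)^{nd}}.
$$
Here we used $\kappa^d\Delta^{2d}D^{d(d-1)/2}\ge\theta^{d(d-1)}$ and $\theta\le1$. Since $nd-d(d+3)/2=d(d-1)/2\ge1$, this implies (\ref{eq_goal}). The proposition is proved.
\end{proof}

\section{Periodization and matrix coefficients}\label{sec_mc}

Let $\pi$ be the representation of $G$ on $L^2(\Gamma\backslash G)$ by right translations. We have $\Theta_y(h*\Psi)=\pi(h)\Theta_y\Psi$, and unfolding gives
\begin{equation}\label{eq_unf}
\langle\Theta_y\Psi_1,\Theta_y\Psi_2\rangle=\sum_{\gamma\in\Gamma}\int_G\Psi_1(gy^{-1}\gamma y)\overline{\Psi_2(g)}\,d\mu(g).
\end{equation}

\begin{lem}\label{l_L2}
If $\Psi$ is supported in a fixed compact set $E$, then $\|\Theta_y\Psi\|_2^2\ll\hgt(y)\|\Psi\|_2^2$.
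\end{lem}

\begin{proof}
The sum defining $\Theta_y\Psi$ has at most $|\Gamma\cap yE^{-1}Ey^{-1}|$ nonzero terms. By Lemma \ref{l_count}, this number is $\ll\mu(WyE^{-1}E)$, which is $O(\hgt(y))$ by the integration formula for the Cartan decomposition. Now apply the Cauchy--Schwarz inequality and unfold.
\end{proof}

Since $n\ge3$, a unitary representation of $G$ without invariant vectors is tempered on every root subgroup $\SL(2,\R)$ \cite[Ch.~V, \S3.3]{ht}. Each $u^-(z)$ lies in a $K$-conjugate of such a subgroup. The bound of \cite{chh} for tempered matrix coefficients therefore gives the following known result.

\begin{thm}\label{th_decay}
For smooth vectors $f_1,f_2\in L^2(\Gamma\backslash G)$ of mean zero,
$$
|\langle\pi(u^-(z))f_1,f_2\rangle|\ll(1+|z|)^{-1+\eps}\mathcal S(f_1)\mathcal S(f_2),
$$
where $\mathcal S$ is the $L^2$ Sobolev norm of order one.
\end{thm}

\section{Proof of Theorem \ref{th_var}}\label{sec_th2}

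We may assume that $T$ is large. For a $d\times n$ matrix $Y=(p,c)$ with $p$ invertible, put
$$
g_Y=\begin{pmatrix}p&c\\0&1/\det p\end{pmatrix},\qquad x=p^{-1}c.
$$
In the coordinates $g=u^-(z)g_Y$, the measure $\mu$ is a constant multiple of $dz\,dY$. We suppress this constant. Then
$$
\sigma_{\alpha,\Lambda}(u^-(z)g_Y)=\Lambda^{-d}\varphi(z/\Lambda)\Phi(Y),
$$
where
\begin{equation}\label{eq_Phi}
\Phi(Y)=\Phi_0(p,x)\int\alpha(\xi)\,e(\Tr\,\xi pp_x^{-1})\,d\xi.
\end{equation}
The function $\Phi_0$ has bounded derivatives, and it is supported where $x\in\supp\phi$ and $\|p-I\|\ll c_0$. By Plancherel's theorem for fixed $x$, $\|\Phi\|_2\ll\|\alpha\|_2$.

\begin{proof}[Proof of (a)]
A smooth partition of unity in $z$ gives
$$
\sigma_{\alpha,\Lambda}=\Lambda^{-d}\sum_{l\in\Z^d,\ |l|\ll\Lambda}u^-(l)*\Psi_l.
$$
The $\Psi_l$ are supported in a fixed compact set, and they and their first derivatives are $O(Q^{d^2+1})$. By Lemma \ref{l_L2}, the mean zero part $f_l$ of $\Theta_y\Psi_l$ satisfies $\mathcal S(f_l)^2\ll\hgt(y)Q^{2d^2+2}$. Expand the square and apply Theorem \ref{th_decay}. The claim follows from
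$$
\Lambda^{-2d}\sum_{l,l'}(1+|l-l'|)^{-1+\eps}\ll\Lambda^{-1+\eps}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of (b)]
Let $s_j(\xi)\ge s$. There is a $j$-dimensional space $E$ of rows such that $|z\xi|\ge s|\mathrm{pr}_Ez|$ for all $z$. By the Cauchy--Binet formula, there is a set $\cI$ of $j$ indices such that $\mathrm{pr}_E$ is bounded below on $\R^{\cI}$ by a constant depending only on $n$. So for some $c_2=c_2(n)>0$,
\begin{equation}\label{eq_cone}
|z\xi|\ge c_2s|z|\quad\hbox{whenever $z$ makes an angle at most $c_2$ with }\R^{\cI}.
\end{equation}
Splitting $\alpha$ into boundedly many pieces, we may assume that $\cI$ does not depend on $\xi$.

Apply a smooth partition of unity in the variables $z_i$, $i\notin\cI$. It writes $\sigma_{\alpha,\Lambda}$ as $\Lambda^{j-d}$ times a sum of $O(\Lambda^{d-j})$ left translates of functions
$$
\Psi(u^-(z)g_Y)=\Lambda^{-j}\varphi_1(z)\Phi(Y).
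$$
Here $\varphi_1$ is a bump function at scale $\Lambda$ in the variables of $\cI$, and at scale $1$ in the others. By the triangle inequality, it suffices to bound $\|\Theta_y\Psi\|_2^2$.

For $h\in G$, define $z(Y,h)$ by $g_Yh=u^-(z(Y,h))g_{Yh}$. By (\ref{eq_unf}),
$$
\|\Theta_y\Psi\|_2^2=\sum_\gamma H(y^{-1}\gamma y),\qquad H(h)=\int\Phi(Yh)\overline{\Phi(Y)}\,\cA(z(Y,h))\,dY,
$$
where $\cA(z)=\Lambda^{-2j}\int\varphi_1(z+z')\overline{\varphi_1(z')}\,dz'$. On the support of $\cA$, the coordinates outside $\cI$ are bounded. Also $(z\cdot\nabla)^\ell\cA\ll\Lambda^{-j}$ for all $\ell\ge0$.

Put $\tau=T^\eps Q/s$. With a smooth radial cutoff, write $\cA=\cA_0+\cA_1$, where $\cA_0$ is supported in $|z|\le2\tau$ and $\cA_1$ in $|z|\ge\tau$. Let $H=H_0+H_1$ be the corresponding decomposition.

\medskip\noindent{\it The term $H_0$.}
Let $\mathbf 1$ be the indicator of $[-1,1]^d$. Then
$$
|\cA_0(z)|\ll\Lambda^{-j}\sum_l(\mathbf 1*\mathbf 1)(z-l),
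$$
where $l$ runs over $O(\tau^j)$ integer points. Put $\Psi^*(u^-(z)g_Y)=\mathbf 1(z)|\Phi(Y)|$. By (\ref{eq_unf}) and Lemma \ref{l_L2},
$$
\sum_\gamma|H_0(y^{-1}\gamma y)|\ll\Lambda^{-j}\sum_l\langle\pi(u^-(l))\Theta_y\Psi^*,\Theta_y\Psi^*\rangle\ll\hgt(y)\Big(\frac\tau\Lambda\Big)^j\|\alpha\|_2^2.
$$

\medskip\noindent{\it The term $H_1$.}
Only $T^{O(A)}$ elements $\gamma$ contribute. So it suffices to show that $H_1(h)$ is smaller than any power of $1/T$, uniformly in $h$.

Let $(r,h_{nn})$ be the last row of $h$. Write $Yh=(p',c')$, $x'=p'^{-1}c'$ and $z=z(Y,h)$. Comparing last rows in the definition of $z$, we get
\begin{equation}\label{eq_row}
z=\frac{rp'^{-1}}{\det p},\qquad h_{nn}=rx'+\frac{\det p}{\det p'}.
\end{equation}
We fix $p$ and integrate over $c$. Suppose that the integrand is nonzero at $c=c_*$, and mark values at this point with an asterisk. Then $|r|\asymp|z_*|\ge\tau$.

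Put $r_0=r/|r|$ and $c=c_*+v/|r|$. Then $p'=p'_*+vr_0$, so $|v|\ll c_0$ on the support. By (\ref{eq_row}),
$$
x=x_*+\frac{p^{-1}v}{|r|},\qquad
x'=x'_*+\frac{\det p}{\det p'_*}\cdot\frac{p'^{-1}v}{|r|},\qquad
z=\frac{z_*}{1+r_0(p'_*)^{-1}v}.
$$
Thus $x-x_*$ and $x'-x'_*$ are $O(1/\tau)$ together with all their derivatives in $v$. The vector $z$ changes only by a scalar factor close to $1$, so $\cA_1(z)$ has bounded derivatives in $v$.

Insert (\ref{eq_Phi}) for both factors $\Phi$, and fix the two frequencies. The phase coming from $\overline{\Phi(Y)}$ has derivatives $O(Q/\tau)$. The phase coming from $\Phi(Yh)$ is
$$
\Tr\,\xi p'p_{x'}^{-1}=\mathrm{const}+\big(r_0p_{x'_*}^{-1}\xi\big)v+\Tr\,\xi p'\big(p_{x'}^{-1}-p_{x'_*}^{-1}\big),
$$
and its last term also has derivatives $O(Q/\tau)$. Since $Q/\tau=T^{-\eps}s\ge1$, the integrand is $e\big((r_0p_{x'_*}^{-1}\xi)v\big)$ times a compactly supported amplitude whose derivatives of order $\ell$ are $O((T^{-\eps}s)^\ell)$.

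The vector $z_*$ has length at least $T^\eps$, and its coordinates outside $\cI$ are bounded. By (\ref{eq_row}), $r_0p_{x'_*}^{-1}$ makes an angle $O(c_0)$ with $z_*$. So if $c_0$ is small, (\ref{eq_cone}) gives $|r_0p_{x'_*}^{-1}\xi|\gg s$. Each integration by parts in $v$ therefore gains a factor $T^{-\eps}$. The remaining integrations, over $p$ and the two frequencies, cost only $T^{O(A)}$.

This proves the required bound for $H_1$. Theorem \ref{th_var} follows, and with it Theorem \ref{th_main}.
\end{proof}

\end{document}
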